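\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{introcor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\CA{{\mathcal A}}
\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}
\def\CR{{\mathcal R}}
\def\tr{{\rm tr}}
\def\Tr{{\rm Tr}}
\def\HS{{\rm HS}}
\def\e{{\rm e}}
\def\ep{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Random matrices from irreducible representations:\\
$O(\log\log|G|)$ random generators make\\ a finite simple group an expander}
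\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Since the work of Haagerup and Thorbj{\o}rnsen, many models of $d$ independent
random unitaries have been shown to behave in operator norm like free Haar
unitaries. In particular their sum has norm of order $\sqrt d$. For random
group elements in an arbitrary irreducible representation of dimension $N$, the
known bound loses a factor $\sqrt{\log N}$. We determine the true worst-case
loss, up to a universal constant, for all $d$. It is at most of order
$\sqrt{\log\log N}$. We use the method to show that $O(\log\log|G|)$ random
elements of any nonabelian finite simple group $G$ give an expanding Cayley
graph, where the Alon--Roichman theorem requires $\log|G|$. We also show that a
bounded number of random permutations has a spectral gap in every irreducible
representation of $S_n$ of dimension between $2$ and $\exp(n^{1-\eta})$, and
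gives a Cayley graph of diameter at most $n^{1+\eta}$.
\end{abstract}

\section{Introduction}

Let $G$ be a compact group, let $\pi$ be a nontrivial irreducible unitary
representation of $G$ of dimension $N$, and let $g_1,\dots,g_d$ be independent
Haar distributed elements of $G$. This paper is about the operator norm of the
random matrix
\begin{equation}\label{eq-sum}
\pi(g_1)+\cdots+\pi(g_d).
\end{equation}
The corresponding sum of the generators in the reduced $C^*$-algebra of the
free group $F_d$, $d\ge2$, has norm $2\sqrt{d-1}$.

Haagerup and Thorbj{\o}rnsen \cite{HT} constructed the first random unitaries
which converge strongly, that is, in the norm of every polynomial, to these
generators. Collins and Male \cite{CM} deduced the same for the defining
representation of $U(n)$. Bordenave and Collins \cite{BC} proved it for the
$(n-1)$-dimensional standard representation of $S_n$, extending Friedman's
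theorem \cite{Fr}. By the polynomial method of \cite{CGTV}, strong convergence
is now known for representations of these two groups of dimension up to
$\exp(n^\alpha)$, for certain $\alpha<\frac12$ (cf.\ \cite{MS}, \cite{CGV},
\cite{Ca}). What happens in larger representations, and in other groups, is a
central open problem of the subject (cf.\ \cite[\S2]{Ma}). Even the order of
magnitude of the norm has not been known. The general bound, which comes from
the noncommutative Khintchine inequality \cite{LP}, is $C\sqrt{d\log N}$.

Our main result gives the optimal bound in terms of $d$ and $N$. Let $k(d,N)$ be
the least $k\in\{1,\dots,d\}$ for which
\[
(\e d/k)^k\ge\log N,
\]
and put $k(d,N)=d$ if there is no such $k$. Throughout, $C$ denotes a universal
constant whose value may change from line to line.

\begin{thmA}
Let $Z_1,\dots,Z_d$ be independent random $N\times N$ matrices such that
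$\|Z_i\|\le1$, $\E Z_i=0$ and $\E|\<Z_ix,y\>|^2\le1/N$ for all unit vectors
$x,y\in\C^N$. Then
\begin{equation}\label{eq-main}
\E\Big\|\sum_{i=1}^dZ_i\Big\|\le C\sqrt{d\cdot k(d,N)}.
\end{equation}
In particular this holds for the sum \eqref{eq-sum}. If $G$ is the affine group
of $\F_p$, $p$ an odd prime, and $\pi$ is its irreducible representation of
dimension $N=p-1$, then the reverse inequality holds as well, for all $d$, with
another universal constant.
\end{thmA}

The matrices $\pi(g_i)$ satisfy the hypotheses by Schur's orthogonality
relations. Thus, for every irreducible representation of dimension $N\ge16$ of
every compact group,
\[
\E\Big\|\sum_{i=1}^d\pi(g_i)\Big\|\le C\sqrt{d\log\log N}.
\]
Moreover the norm has the free order of magnitude $\sqrt d$ as soon as
$d\ge(\log N)^\ep$, for any fixed $\ep>0$. The universality principle of
Brailovskaya and van Handel \cite{BvH}, which gives sharp constants, applies
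when $d\gg(\log N)^4$.

For a finite group $G$, put
\[
\lambda(G;g_1,\dots,g_d)=\max_\pi\Big\|\frac1{2d}\sum_{i=1}^d
\big(\pi(g_i)+\pi(g_i)^*\big)\Big\|,
\]
where $\pi$ runs over the nontrivial irreducible representations. This is the
second largest absolute value of an eigenvalue of the normalized adjacency
matrix of the Cayley graph. Alon and Roichman \cite{AR} proved in 1994 that it
is small for $O(\log|G|)$ random elements; see also \cite{LR}. For simple groups
of Lie type of bounded rank, two random elements give an expander (\cite{BG},
\cite{BGGT}). For the alternating groups, expanding generating sets of bounded
size were constructed by Kassabov \cite{Ka}. But for random elements of $A_n$,
or of a classical group of unbounded rank, we know of no earlier improvement of
the order $\log|G|$. We prove

\begin{thmB}
For every $\ep>0$ there is a constant $C_\ep$ with the following property. If
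$G$ is a nonabelian finite simple group, $d\ge C_\ep\log\log|G|$, and
$g_1,\dots,g_d$ are independent and uniform in $G$, then
\[
\E\,\lambda(G;g_1,\dots,g_d)\le\ep .
\]
For $G=A_n$, and any fixed $\delta>0$, the conclusion holds for
$d\ge\delta\log n$ when $n$ is large.
\end{thmB}

So the number of random generators needed for $A_n$ drops from $n\log n$ to
$o(\log n)$. The proof for $A_n$ rests on the following result, in which $d$ is
bounded. Recall that the largest irreducible representations of $S_n$ have
dimension $\exp(n^{1+o(1)})$.

\begin{thmC}
For all $\eta,\ep>0$ there is a $d_0$ such that the following holds for each
$d\ge d_0$. If $g_1,\dots,g_d$ are independent and uniform in $S_n$, then with
probability tending to $1$ as $n\to\infty$,
\[
\Big\|\frac1{2d}\sum_{i=1}^d\big(\pi(g_i)+\pi(g_i)^*\big)\Big\|\le\ep
\]
simultaneously for all irreducible representations $\pi$ of $S_n$ with
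$1<\dim\pi\le\exp(n^{1-\eta})$.
\end{thmC}

In Section~\ref{sec-other} we derive three consequences.

\begin{introcor}
For each $\eta>0$ there is a $d$ such that, with probability tending to $1$, the
Schreier graphs of $d$ random permutations acting on $t$-tuples of distinct
points are expanders, uniformly for all $t\le n^{1-\eta}$.
\end{introcor}

Cassidy \cite{Ca} obtained the optimal spectral gap, for every $d\ge2$, when
$t\le n^\alpha$ with a small explicit $\alpha>0$.

\begin{introcor}
For each $\eta>0$ there is a $d$ such that, with probability tending to $1$, $d$
random elements of $S_n$ generate $A_n$ or $S_n$, and the Cayley graph has
diameter at most $n^{1+\eta}$.
\end{introcor}

Counting shows that the diameter is at least of order $n\log n$. The earlier
bound $n^2(\log n)^C$ is due to Helfgott, Seress and Zuk \cite{HSZ}, and holds
already for $d=2$.

\begin{introcor}
Let a finite group act $2$-transitively on a set $\Omega$, $|\Omega|\ge17$. The
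Schreier graph of $d$ random elements has expected normalized second eigenvalue,
in absolute value, at most $C(\log\log|\Omega|/d)^{1/2}$.
\end{introcor}

We stress what is not proved here. We do not obtain the sharp constant
$2\sqrt{d-1}$; by Theorem~A it is false in general. And it remains open whether
a bounded number of random permutations gives an expanding Cayley graph of
$A_n$.

We end the introduction with an outline of the proofs. Let $X_I$ be the average
of self-adjoint contractions $Z_i$ over $i\in I$. Instead of the largest
eigenvalue of $X_I$ we follow the \emph{proportion} $\tau$ of eigenvalues above
a threshold $\theta$. The moment method makes $\tau$ exponentially small in
$|I|$, and this is why it needs $\log N$ summands to reach $\tau<1/N$. We make
$\tau$ doubly exponentially small.

The main step is a deterministic ``resampling trick'' (\S\ref{sec-trick}).
Remove two small random subsets $T,T'$ from $I$, leaving $S$. An eigenvector of
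$X_I$ is an approximate eigenvector of each of $X_S$, $X_T$ and $X_{T'}$. It
follows that large eigenvalues of $X_I$ produce large singular values of
\[
P'X_TP,
\]
where $P$ is the spectral projection of $X_S$ for $]\theta,\infty[$, and $P'$ is
the range projection of $X_{T'}P$. When the $Z_i$ are independent, $X_T$ is
independent of these two small projections, and so $P'X_TP$ has very few large
singular values (\S\ref{sec-mom}). In this way $2s$ new summands replace $\tau$
by $\tau^{6\sqrt s}$, while the threshold hardly moves. Iteration gives
Theorem~A (\S\ref{sec-main}).

For permutations one can go faster (\S\ref{sec-perm}). A spectral gap on
$t$-tuples makes long random words behave like uniform permutations on any $t$
points. We insert fresh letters between $m$ such words, and show that the result
very rarely has many fixed points. The resampling trick turns this into a
spectral gap on $mt$-tuples, where $m$ is a small power of $n$. Theorem~B is
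proved in \S\ref{sec-simple}. The general plan of first showing that there are
few exceptional eigenvalues, and then that there are none, goes back to Sarnak
and Xue \cite{SX}, who used multiplicities for the second step.

\section{A resampling trick}\label{sec-trick}

We write $\Tr$ for the trace, $\tr$ for the normalized trace, and
$\|\cdot\|_\HS$ for the Hilbert--Schmidt norm given by $\Tr$. For a self-adjoint
matrix $A$, let $\nu(A,\theta)$ be the number of eigenvalues $>\theta$. For any
matrix $A$, let $\sigma(A,\theta)$ be the number of singular values
$\ge\theta$. Both are counted with multiplicity.

Let $(Z_i)_{i\in I}$ be a finite family of self-adjoint contractions in
$M_N(\C)$, and put
\[
X_J=\frac1{|J|}\sum_{i\in J}Z_i,\qquad(\emptyset\ne J\subseteq I).
\]
A \emph{splitting of width $s$} is a partition $(S,T,T')$ of $I$ with
$|T|=|T'|=s$. Given a splitting and a number $\theta$, we let $P$ be the
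spectral projection of $X_S$ for $]\theta,\infty[$, and $P'$ the projection onto
the range of $X_{T'}P$. Both have rank at most $\nu(X_S,\theta)$, and neither
depends on $(Z_i)_{i\in T}$.

\begin{lemma}\label{lem-trick}
Assume that $|I|\ge4s$ and $\theta\ge51/\sqrt s$, and put
$\kappa=16\sqrt s/|I|$. Then at least half of all splittings of width $s$
satisfy
\[
\nu(X_I,\theta+\kappa)\le2\,\sigma(P'X_TP,\theta/2).
\]
\end{lemma}

\begin{proof}
Let $Q$ be the spectral projection of $X_I$ for $]\theta+\kappa,\infty[$, and
let $\nu$ be its rank. We may assume $\nu>0$. Let $B=\theta X_I^{-1}Q$, the
inverse being taken on the range of $Q$. Thus $B=QB$ is a contraction and
$X_IB=\theta Q$.

Choose the splitting uniformly at random. If $u$ vectors are sampled without
replacement from a family of vectors of norm at most $a$ in a Hilbert space,
then the mean square distance from the sample mean to the mean of the family is
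at most $a^2/u$. We apply this three times in Hilbert--Schmidt norm.

First, $X_I-X_S=\frac{2s}{|I|-2s}(X_{T\cup T'}-X_I)$, so that
$\E\|(X_I-X_S)Q\|_\HS^2\le8s\nu/|I|^2$. If $X_Iv=\lambda v$ with
$\lambda>\theta+\kappa$, then
\[
\|(X_I-X_S)v\|\ge\|(\lambda-X_S)(1-P)v\|\ge\kappa\|(1-P)v\|.
\]
Summing over an orthonormal eigenbasis of the range of $Q$, we get
\begin{equation}\label{eq-t1}
\E\|(1-P)Q\|_\HS^2\le\nu/32 .
\end{equation}
Secondly,
\begin{equation}\label{eq-t2}
\E\|(X_T-X_I)B\|_\HS^2\le\nu/s .
\end{equation}
Thirdly, condition on $S$. Then $P$ is fixed, $T$ is a random half of
$T\cup T'$, and $X_T-X_{T'}=2(X_T-X_{T\cup T'})$. Hence
\begin{equation}\label{eq-t3}
\E\|(X_T-X_{T'})PQ\|_\HS^2\le4\nu/s .
\end{equation}

Let $R$ be the positive operator on the range of $Q$ given by
\[
\<Rv,v\>=4\|(1-P)v\|^2+\frac{64}{\theta^2}
\Big(\|(X_T-X_I)Bv\|^2+\|(X_T-X_{T'})Pv\|^2\Big).
\]
By \eqref{eq-t1}--\eqref{eq-t3},
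$\E\,\Tr R\le\nu/8+320\nu/(s\theta^2)\le\nu/4$. So $\Tr R\le\nu/2$ for at least
half of the splittings. For such a splitting, $R\le1$ on a subspace $V$ of
dimension at least $\nu/2$. If $v\in V$ is a unit vector, then
\begin{align*}
\|X_TPv\|\ge|\<X_TPv,Bv\>|
&=\big|\theta\|Pv\|^2+\<Pv,(X_T-X_I)Bv\>\big|\\
&\ge\tfrac34\theta-\tfrac18\theta .
\end{align*}
Since $(1-P')X_{T'}P=0$, we also have $\|(1-P')X_TPv\|\le\theta/8$. Therefore
$\|P'X_TPv\|\ge\theta/2$ for all unit vectors in $V$, and the min-max principle
gives $\sigma(P'X_TP,\theta/2)\ge\nu/2$.
\end{proof}

We now let the matrices be random. To treat many representations at once, we
consider a finite index set $\CA$, and for $i=1,\dots,d$ a random tuple
$(Z_i^\alpha)_{\alpha\in\CA}$ of self-adjoint contractions of sizes $N_\alpha$.
The $d$ tuples are assumed independent. The index $\alpha$ will be suppressed on
$X_J$, $P$ and $P'$.

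\begin{corollary}\label{cor-trick}
Let $I\subseteq\{1,\dots,d\}$ and $s,\theta,\kappa$ be as in
Lemma~{\rm\ref{lem-trick}}, and let $x_\alpha>0$. Then
\[
\PP\big(\exists\alpha\colon\nu(X_I,\theta+\kappa)>x_\alpha\big)\le
2\max_{(S,T,T')}\PP\big(\exists\alpha\colon2\sigma(P'X_TP,\theta/2)>x_\alpha\big).
\]
\end{corollary}

\begin{proof}
Whenever the event on the left occurs, the event on the right occurs for at
least half of the splittings. Now take expectations.
\end{proof}

\begin{proposition}[Iteration]\label{prop-iter}
Let $s,k\in\N$, $d\ge4sk$ and $\theta\ge51/\sqrt s$. Let $\tau_0,\dots,\tau_k$
be positive numbers, which may depend on $\alpha$. Assume that for all $\alpha$,
all $j<k$, all $T$ with $|T|=s$, and all nonrandom projections $P,P'$ of rank at
most $\tau_jN_\alpha$,
\[
\PP\big(2\sigma(P'X_TP,\theta/2)>\tau_{j+1}N_\alpha\big)\le q_\alpha .
\]
Put
$p_0=\max_{|I|=d-2sk}\PP(\exists\alpha\colon\nu(X_I,\theta)>\tau_0N_\alpha)$.
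Then, with $X=X_{\{1,\dots,d\}}$,
\[
\PP\big(\exists\alpha\colon\nu(X,\theta+8/\sqrt s)>\tau_kN_\alpha\big)\le
2^k\Big(p_0+2\sum_\alpha q_\alpha\Big).
\]
\end{proposition}

\begin{proof}
Put $\theta_j=\theta+32j\sqrt s/d$, so that $\theta_k\le\theta+8/\sqrt s$, and
let
\[
p_j=\max_{|I|=d-2s(k-j)}
\PP\big(\exists\alpha\colon\nu(X_I,\theta_j)>\tau_jN_\alpha\big).
\]
The sets $I$ in the definition of $p_{j+1}$ have $|I|\ge d/2+2s\ge4s$. Apply
Corollary~\ref{cor-trick} to such a set, with the threshold $\theta_j$, and fix
a splitting. Outside an event of probability $p_j$, which depends only on the
matrices indexed by $S$, all the projections $P,P'$ have rank at most
$\tau_jN_\alpha$. Conditioning on the matrices indexed by $S\cup T'$, and using
$\theta_j\ge\theta$, we obtain $p_{j+1}\le2(p_j+\sum_\alpha q_\alpha)$. The
proposition follows by induction.
\end{proof}

\section{Moment estimates}\label{sec-mom}

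In this section $Z_1,\dots,Z_d$ are independent self-adjoint random $N\times N$
matrices satisfying
\begin{equation}\label{eq-adm}
\|Z_i\|\le1,\qquad\E Z_i=0,\qquad\E|\<Z_ix,y\>|^2\le2/N,\qquad(\|x\|=\|y\|=1).
\end{equation}
The first lemma supplies the hypothesis of Proposition~\ref{prop-iter}. It is a
matrix Bennett inequality, proved by the method of Ahlswede and Winter
\cite{AW}; see also \cite{Tr}.

\begin{lemma}\label{lem-bennett}
Let $|T|=s$, $\theta\ge51/\sqrt s$ and $0<\tau\le(2s)^{-2}$. If $P,P'$ are
nonrandom projections of rank at most $\tau N$, then
\[
\PP\big(2\sigma(P'X_TP,\theta/2)>\tau^{6\sqrt s}N\big)\le4\e\,\tau^{6\sqrt s}.
\]
\end{lemma}

\begin{proof}
Consider the centered self-adjoint contractions
\[
Y_i=\begin{pmatrix}0&P'Z_iP\\PZ_iP'&0\end{pmatrix},\qquad(i\in T).
\]
Summing \eqref{eq-adm} over an orthonormal basis of the range of $P$ gives
$\E Z_iPZ_i\le2\tau$, and similarly for $P'$. Hence $\E Y_i^2\le2\tau$. Define
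$\beta>0$ by $\e^\beta=\tau^{-1/2}$. Since
$\e^{\beta y}\le1+\beta y+\e^\beta y^2$ for $|y|\le1$, we have
$\|\E\,\e^{\beta Y_i}\|\le\exp(2\sqrt\tau)\le\e^{1/s}$. Repeated use of the
Golden--Thompson inequality and of independence gives
\[
\E\,\Tr\exp\Big(\beta\sum_{i\in T}Y_i\Big)\le2\e N .
\]
Each singular value $\ge\theta/2$ of $P'X_TP$ gives an eigenvalue
$\ge s\theta/2\ge24\sqrt s$ of $\sum_iY_i$. Therefore
$\E\,\sigma(P'X_TP,\theta/2)\le2\e N\tau^{12\sqrt s}$, and Markov's inequality
finishes the proof.
\end{proof}

The second lemma will start the iteration. For a self-adjoint random matrix $A$
we put $\|A\|_{2q}=(\E\,\tr A^{2q})^{1/2q}$.

\begin{lemma}\label{lem-mom}
Let $I\subseteq\{1,\dots,d\}$ and let $q\ge2$ be an integer. Then
\begin{itemize}
\item[\rm(i)] $\|\sum_{i\in I}Z_i\|_{2q}\le C\sqrt{dq}$,
\item[\rm(ii)] $\|\sum_{i\in I}Z_i\|_{2q}\le C(\sqrt d+qd^{1/3})$, if $q\le N$.
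\end{itemize}
\end{lemma}

\begin{proof}
(i) follows by symmetrization from the noncommutative Khintchine inequality
$\|\sum\epsilon_iA_i\|_{2q}\le C\sqrt q\,\|\sum A_i^2\|^{1/2}$, valid for
self-adjoint $A_i$ and independent signs $\epsilon_i$ (cf.\ \cite{LP},
\cite[\S9.8]{Pi}).

(ii) We use Lindeberg's method. Let $G_i$ be independent centered Gaussian
self-adjoint matrices with the same covariances as the $Z_i$, and independent of
them. For $J\subseteq I$ and a unit vector $x$, the variable
$\<\sum_{i\in J}G_ix,x\>$ is Gaussian of variance at most $2|J|/N$. The unit
sphere has a $\frac14$-net with at most $9^{2N}$ points, and the norm of a
self-adjoint matrix is at most twice the largest absolute value of its quadratic
form on the net. Since $q\le N$, it follows that
\begin{equation}\label{eq-gauss}
\Big\|\sum_{i\in J}G_i\Big\|_{2q}\le C|J|^{1/2}.
\end{equation}
Replace the $Z_i$ by the $G_i$ one at a time, and let $M$ be the largest norm
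$\|\cdot\|_{2q}$ among the sums which occur. Two consecutive sums have the form
$A+Z_i$ and $A+G_i$, with $A$ independent of $Z_i$ and $G_i$. By Jensen's
inequality and convexity, $\|A+uZ_i\|_{2q}\le M$ and $\|A+uG_i\|_{2q}\le M$ for
$0\le u\le1$. In the Taylor expansions in $u$ of the $2q$-th powers of these two
norms, the terms of order at most $2$ agree. So H\"older's inequality and
\eqref{eq-gauss} give
\[
\big|\|A+Z_i\|_{2q}^{2q}-\|A+G_i\|_{2q}^{2q}\big|\le
(2q)^3M^{2q-3}\big(\|Z_i\|_{2q}^3+\|G_i\|_{2q}^3\big)\le Cq^3M^{2q-3}.
\]
Thus $M^{2q}\le(C\sqrt d)^{2q}+Cdq^3M^{2q-3}$. One of the two terms is at least
$M^{2q}/2$, and (ii) follows.
\end{proof}

\section{Proof of the main theorem}\label{sec-main}

\begin{proof}[Proof of the upper bound in Theorem {\rm A}]
Put $k=k(d,N)$. If $d<16k$, the trivial bound $d$ suffices. So assume
$d\ge16k$; then $(\e d/k)^k\ge\log N$. We replace $Z_i$ by
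$\big(\begin{smallmatrix}0&Z_i\\Z_i^*&0\end{smallmatrix}\big)$. These matrices
satisfy \eqref{eq-adm} in dimension $N'=2N$, and the largest eigenvalue of their
sum is the norm to be estimated.

Let $q=4k+\lceil2\log d\rceil$. If $k\ge\log d$ then $q\le7k$, and otherwise
$q\le7\log d$. In the second case, if $N'<q$, then Lemma~\ref{lem-mom}(ii) with
$N'$ in place of $q$ gives
\[
\E\Big\|\sum_iZ_i\Big\|\le(N')^{1/2N'}\Big\|\sum_iZ_i\Big\|_{2N'}\le C\sqrt d,
\]
and we are done. In all remaining cases, one of the two parts of
Lemma~\ref{lem-mom} gives a universal $C_1$ such that
\[
\|X_I\|_{2q}\le C_1\sqrt{k/d},\qquad(|I|\ge d/2).
\]
Now put
\[
s=\Big\lfloor\frac d{16k}\Big\rfloor,\quad
\theta=\max\Big\{\frac{51}{\sqrt s},\,4C_1\sqrt{\frac kd}\Big\},\quad
\tau_0=2^{-4k}d^{-2},\quad\tau_{j+1}=\tau_j^{6\sqrt s}.
\]
Note that $s\ge d/(32k)$ and $\tau_0\le(2s)^{-2}$. We apply
Proposition~\ref{prop-iter} with $4k$ steps and a single index $\alpha$. For
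$|I|\ge d/2$ we have $\E\,\nu(X_I,\theta)\le4^{-2q}N'\le\tau_0^2N'$, so
$p_0\le\tau_0$. By Lemma~\ref{lem-bennett} we may take $q_\alpha=4\e\tau_0$.
Moreover
\[
(6\sqrt s)^{4k}=(36s)^{2k}\ge(d/k)^{2k}\ge(\e d/k)^k\ge\max\{1,\log N\}.
\]
As $\tau_0\le\e^{-2}$, this gives $\tau_{4k}N'<1$. Hence, except with
probability $2^{4k}(1+8\e)\tau_0\le23d^{-2}$, the average $X$ has no eigenvalue
above $\theta+8/\sqrt s\le C\sqrt{k/d}$. Since always $\|X\|\le1$,
\eqref{eq-main} follows.
\end{proof}

The affine group $\{x\mapsto ax+b\}$ of $\F_p$ acts irreducibly on
$\ell^2(\F_p^\times)$ by
\[
(\pi(a,b)f)(\xi)=\exp(2\pi{\rm i}\,b\xi/p)\,f(a\xi).
\]
It is well known that solvable groups of bounded derived length are poor
expanders (cf.\ \cite{LW}). We need the following quantitative form.

\begin{proposition}\label{prop-affine}
Let $1\le k\le d$, and assume that $\log p>2d\binom d{k-1}$. Then for all
elements $g_i=(a_i,b_i)$ of the affine group,
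\[
\Big\|\sum_{i=1}^d\pi(g_i)\Big\|\ge\tfrac12\sqrt{k(d-k+1)}.
\]
\end{proposition}

\begin{proof}
For $J\subseteq\{1,\dots,d\}$ put $a_J=\prod_{j\in J}a_j$. There are
$L=d\binom d{k-1}$ pairs $(i,J)$ with $|J|=k-1$, and $p>6^L$. By the pigeonhole
principle there is a $\xi_0\in\F_p^\times$ such that $b_ia_J\xi_0/p$ is within
$\frac16$ of an integer for all these pairs. Let
\[
f_j(\xi)=\big|\{J\colon|J|=j,\ a_J\xi_0=\xi\}\big|^{1/2},
\]
so that $\|f_j\|^2=\binom dj$. The number of sets $J$ with $|J|=k-1$,
$i\notin J$ and $a_J\xi_0=\xi$ is at most $f_{k-1}(\xi)^2$ and at most
$f_k(a_i\xi)^2$. Therefore
\[
{\rm Re}\sum_i\<\pi(g_i)f_k,f_{k-1}\>\ge
\frac12\sum_i\sum_\xi f_k(a_i\xi)f_{k-1}(\xi)\ge\frac d2\binom{d-1}{k-1}.
\]
Division by $\|f_k\|\|f_{k-1}\|$ gives the result.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem {\rm A}]
Let $k_0=k(d,p-1)$. The $\pi(g_i)$ are independent centered unit vectors for the
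inner product given by $\tr$. The length of their sum has second moment $d$ and
fourth moment at most $3d^2$, so $\E\|\sum\pi(g_i)\|\ge\sqrt{d/3}$ by H\"older's
inequality. This settles the case $k_0\le10$. Otherwise let
$k=\lfloor(k_0-1)/10\rfloor\ge k_0/20$ and $x=\e d/(10k)\ge\e$. Then
\[
2d\binom d{k-1}\le(\e d/k)^{2k}=(10x)^{2k}\le x^{10k}<\log p,
\]
where the last inequality holds because $10k<k_0$. Now apply
Proposition~\ref{prop-affine}.
\end{proof}

\section{A bounded number of random permutations}\label{sec-perm}

From now on $g_1,\dots,g_d$ are independent and uniform in a finite group. For a
representation $\pi$ we put $Z_i=\frac12(\pi(g_i)+\pi(g_i)^*)$, and
$X=X_{\{1,\dots,d\}}$ as before. If $\pi$ is irreducible and nontrivial, these
matrices and their negatives satisfy \eqref{eq-adm}. When we apply
Section~\ref{sec-trick} to a set of representations, the index set $\CA$ contains
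each representation twice, once with $Z_i$ and once with $-Z_i$. ``With high
probability'' means with probability tending to $1$ as $n\to\infty$.

Theorem C is contained in the following statement.

\begin{theorem}\label{thm-perm}
For $0<\eta\le\frac14$ and $\ep>0$ there is a $d_0$ such that for each
$d\ge d_0$ the following holds with high probability. In every irreducible
representation of $S_n$ of dimension $N>1$, fewer than $\exp(-n^{1-\eta})N$
eigenvalues of $X$ lie outside $[-\ep,\ep]$.
\end{theorem}

We shall use the following known facts. Here $\chi$ runs over the irreducible
characters of $S_n$.
\begin{itemize}
\item[(a)] For each $a>0$ there is a $b>0$ such that, for large $n$,
$|\chi(g)|\le\chi(1)^{1-b}$ for all $\chi$ and all $g$ with at most $n^{1-a}$
fixed points (\cite[Thm.~B]{MSP}, \cite[Thm.~1.3]{LaSh}).
\item[(b)] For each $a>0$, $\sum_{\chi(1)>1}\chi(1)^{-a}\to0$ as $n\to\infty$
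\cite[Thm.~2.6]{LS2}. There are at most $\e^{3\sqrt n}$ characters $\chi$, and
for $n\ge5$, $\chi(1)>1$ implies $\chi(1)\ge n-1$.
\item[(c)] For each $\ep>0$ and each sufficiently large $d$, with high
probability $\|X\|\le\ep$ in the $(n-1)$-dimensional standard representation
(\cite{BS}, \cite{Fr}).
\end{itemize}

Let $\varphi(g)$ denote the proportion of points fixed by $g\in S_n$, and let
$(n)_t=n(n-1)\cdots(n-t+1)$. We call a random permutation $c$
\emph{$t$-spread} if $\PP(c\mathbf x=\mathbf y)\le2/(n)_t$ for all $t$-tuples
$\mathbf x,\mathbf y$ of distinct points. The point of the next lemma is that
its exponent is $mt$, although each $c_i$ is controlled on only $t$ points. The
technique of revealing trajectories one at a time is due to Broder and Shamir
\cite{BS}.

\begin{lemma}\label{lem-word}
Let $n$ be large, $12\le m\le n^{1/10}$ and $1\le t\le n/2$. Let
$c_1,\dots,c_m$ be $t$-spread, let $h_1,\dots,h_s$ be uniform in $S_n$, and let
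all these be independent. Let $u_1,\dots,u_m$ be reduced words of length $2$ in
the $h_j^{\pm1}$, and put $w=c_mu_m\cdots c_1u_1$. Then
\[
\E\,\varphi(w)^{mt}\le n^{-mt/4}+(13m^3t/n)^{mt}.
\]
\end{lemma}

\begin{proof}
Write $u_i=x_i'x_i$ with letters $x_i,x_i'$. For a point $y$, put $z_1=y$ and
$z_{i+1}=c_iu_iz_i$. We call $\Sigma_i=\{z_i,x_iz_i,u_iz_i\}$, $i=1,\dots,m$, the
\emph{segments} of the trajectory of $y$. If $y$ is uniform and independent of
the permutations, then each of these $3m$ points is uniform. Let $\CE$ be the
event that every segment meets another segment. For fixed $c=(c_i)$ define
\[
\rho(c)=\PP_{y,h}(wy=y),\qquad\rho_0(c)=\PP_{y,h}(\CE).
\]

\emph{Step} I. We show that for all $c$ and $r\in\N$,
\begin{equation}\label{eq-w1}
\E_h\,\varphi(w)^r\le\big(\rho(c)+12m^2r/n\big)^r .
\end{equation}
The left-hand side is the probability that $w$ fixes $r$ independent uniform
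points. Reveal their trajectories one after another. Before a given trajectory,
at most $2mr$ values $h_j(a)=b$ have been revealed. Let $U$ be the set of all
these points $a,b$, so that $|U|\le4mr$.

Conditionally, $h$ is uniform among the tuples with the revealed values. Such a
tuple is obtained from an unconditioned uniform tuple $\tilde h$ by imposing the
values one at a time: to impose $a\mapsto b$ on a permutation $\gamma$, multiply
$\gamma$ on the left by the transposition of $b$ and $\gamma(a)$. This changes
only the arrows leaving $a$ and entering $b$. So if the $\tilde h$-trajectory of
the new point avoids $U$, it is also its $h$-trajectory. It meets $U$ with
probability at most $3m|U|/n$. Hence the conditional probability that the new
point is fixed is at most $\rho(c)+12m^2r/n$, which proves \eqref{eq-w1}.

\emph{Step} II. We show that for all $c$,
\begin{equation}\label{eq-w2}
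\rho(c)\le\rho_0(c)+3m/n .
\end{equation}
It suffices to bound by $3/n$, for each $i$, the probability that $wy=y$ and
$\Sigma_i$ meets no other segment. After a cyclic rotation of $w$ we may assume
$i=1$. After renaming and inverting letters we may assume $x_1=h_1$. The event
$h_1y=y$ has probability $1/n$. Let $\CE'$ be the event that $wy=y$, $h_1y\ne y$,
and $\Sigma_1$ meets no other segment.

On $\CE'$ the arrow of $h_1$ leaving $y$ is used, in either direction, only in
the first step of the trajectory. Indeed $x_1'\ne h_1^{-1}$, $h_1y\ne y$, and
$y$ lies in no other segment. Let $y'$ be a further independent uniform point,
and let $h'$ arise from $h$ by replacing $h_1$ with $h_1\circ(y\;y')$. Given
$(y,h)\in\CE'$, with probability at least $1-2m/n\ge\frac12$ the trajectory does
not use the arrow of $h_1$ leaving $y'$. In that case the $h'$-trajectory of $y'$
goes to $h_1y$ and then follows the old trajectory, so that $w(h')y'=y$. But
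$h',y,y'$ are independent and uniform, so the last event has probability $1/n$.
Thus $\PP(\CE')\le2/n$, and \eqref{eq-w2} follows.

\emph{Step} III. We show that
\begin{equation}\label{eq-w3}
\PP\big(\rho_0(c)>2mt/n\big)\le n^{-mt/4}.
\end{equation}
Take $t$ independent copies $(y^j,h^j)$ of $(y,h)$, and form their trajectories
$(z_i^j)$ with the same $c$. Let $\CF$ be the event that all of them lie in
$\CE$ and that, for each $i$, the $t$ points $u_i(h^j)z_i^j$ are distinct. Adding
the copies one at a time, we see that if $\rho_0(c)>2mt/n$, then
\[
\PP(\CF\mid c)\ge(\rho_0(c)-mt/n)^t\ge n^{-t}.
\]

On the other hand, fix $h^1,\dots,h^t$. Then $\CF$ is a condition on the array
$(z_i^j)_{i\le m,\,j\le t}$. Since the $c_i$ are independent and $t$-spread, an
array satisfying it occurs with probability at most
$n^{-t}(2/(n)_t)^{m-1}\le(4/n)^{mt}$. To count these arrays, fix $j$. The graph
on $\{1,\dots,m\}$ which records the intersections of segments has no isolated
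vertex, so it has a spanning forest with at most $m/2$ roots. There are at most
$(m+1)^m$ rooted forests. There are $n$ choices of $z_i^j$ at a root, and at most
$9$ at any other vertex once the segment of its parent is known. Therefore
\[
\PP(\CF)\le(4/n)^{mt}\big((m+1)^m9^mn^{m/2}\big)^t
=\big(36(m+1)/\sqrt n\big)^{mt}\le n^{-mt/3}.
\]
So the left-hand side of \eqref{eq-w3} is at most
$n^{t-mt/3}\le n^{-mt/4}$.

Finally, combine \eqref{eq-w1} for $r=mt$ with \eqref{eq-w2} and \eqref{eq-w3}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm-perm}}]
Define $t_0=1$ and
$t_{j+1}=\min\{t_j\lfloor n^{\eta/10}\rfloor,\lfloor n^{1-\eta}\rfloor\}$. With
$J=\lceil10/\eta\rceil$ we have $t_J=\lfloor n^{1-\eta}\rfloor$ for large $n$. Let
$\CR_j$ be the set of irreducible representations with $1<N\le n^{t_j}$ if
$1\le j<J$, and let $\CR_J$ be the set of all those with $N>1$. Consider the
following assertions. Each is understood to hold with high probability, for
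every $\ep>0$ and every fixed $d$ which is large enough in terms of $\eta$ and
$\ep$.
\begin{itemize}
\item[$(G_j)$] $\|X\|\le\ep$ on the functions of mean zero on the set of
$t_j$-tuples of distinct points.
\item[$(H_j)$] For all $\pi\in\CR_j$, fewer than $N/\min\{N,n^{t_j}\}$
eigenvalues of $X$ lie outside $[-\ep,\ep]$.
\end{itemize}
When $N\le n^{t_j}$, $(H_j)$ says that there are no such eigenvalues. The
representation in $(G_j)$ has dimension less than $n^{t_j}$, and it contains
neither the trivial nor the sign representation. So $(H_j)$ implies $(G_j)$.
Further, $(G_0)$ is (c), and $(H_J)$ implies the theorem. It remains to prove
$(H_{j+1})$, assuming $(G_j)$ and, if $j\ge1$, also $(H_j)$.

Write $t=t_j$. The representations with $N<n^{t/2}$ are covered by $(H_j)$, and
for $j=0$ there are none. Let $\CR$ consist of the remaining $\pi\in\CR_{j+1}$,
and put $M=M_\pi=\min\{N,n^{t_{j+1}}\}$. By (b), and since
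$t_J\ge\lfloor n^{3/4}\rfloor$,
\begin{equation}\label{eq-zeta}
\sum_{\pi\in\CR}M_\pi^{-a}\to0\qquad\text{for every }a>0 .
\end{equation}

\emph{Step} I: \emph{traces of words.} For $\pi\in\CR$ let $m$ be the least even
integer $\ge12$ with $n^{mt}\ge M$. For large $n$,
\[
M\ge n^{mt/24},\qquad m\le2n^{\eta/10},\qquad mt\le12n^{1-\eta},
\]
and so $13m^3t/n\le n^{-\eta/2}$. For $w$ as in Lemma~\ref{lem-word} we get
$\E\,\varphi(w)^{mt}\le2n^{-\eta mt/2}$, and hence
$\PP(\varphi(w)>n^{-\eta/4})\le2n^{-\eta mt/4}$. Let $b$ correspond to
$a=\eta/4$ in (a), and put $\gamma=\min\{\eta/4,b/24\}$. Then
\begin{equation}\label{eq-char}
\E|\tr\,\pi(w)|\le2n^{-\eta mt/4}+N^{-b}\le3n^{-\gamma mt}.
\end{equation}

\emph{Step} II: \emph{few large eigenvalues.} Let $0<\ep<1$ and
$\theta=\ep/3$. Fix $s$ with $\theta\ge51/\sqrt s$ and
$6\sqrt s\cdot\gamma/4\ge2$. Let $d\ge6s$ be so large that
$16\sqrt s/(d-2s)\le\theta$, and that $(G_j)$ holds for $d-4s$ permutations with
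$\theta_0=\theta^{4/\gamma}$ in place of $\ep$. We claim that for $|I|=d-2s$, with
high probability,
\begin{equation}\label{eq-few}
\nu(\pm X_I,2\theta)\le M^{-\gamma/4}N\qquad\text{for all }\pi\in\CR .
\end{equation}

Fix a splitting $(S,T,T')$ of $I$ of width $s$. Condition on $(g_i)_{i\in S}$,
and assume that the estimate $(G_j)$ with $\theta_0$ holds for $X_S$, as it does
with high probability. Let $\ell$ be the least integer with
$\theta_0^{2\ell}\le n^{-t}$. Then the product of $2\ell$ independent uniform
letters $g_i^{\pm1}$, $i\in S$, is $t$-spread. Put
\[
H=X_T^2-\frac1{2s}.
\]
This is a combination of the matrices $\pi(u)$, where $u$ runs over the reduced
words of length $2$ in the $g_i^{\pm1}$, $i\in T$. Its coefficients are positive
with sum at most $1$. Thus \eqref{eq-char} gives, for the conditional
expectation,
\begin{equation}\label{eq-YH}
\E\,\tr(X_S^\ell HX_S^\ell)^m=\E\,\tr(X_S^{2\ell}H)^m\le3n^{-\gamma mt}.
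\end{equation}

Write $\sigma=\sigma(P'X_TP,\theta/2)$. The range of $P$ contains a subspace $V$
of dimension $\sigma$ on which $\|X_Tv\|\ge\frac\theta2\|v\|$, and therefore
$\<Hv,v\>\ge\frac18\theta^2\|v\|^2$. Each $v\in V$ equals $X_S^\ell v'$ for a
unique $v'$ in the range of $P$, and $\|v\|\ge\theta^\ell\|v'\|$. So
$X_S^\ell HX_S^\ell$ has at least $\sigma$ eigenvalues
$\ge\frac18\theta^{2\ell+2}$. By the choice of $\ell$,
\[
8\theta^{-2\ell-2}\le8\theta^{-4}n^{\gamma t/4}\le n^{\gamma t/2}
\]
for large $n$. As $m$ is even, \eqref{eq-YH} now yields
$\E\,\sigma\le3n^{-\gamma mt/2}N\le3M^{-\gamma/2}N$. Hence
\[
\PP(2\sigma>M^{-\gamma/4}N)\le6M^{-\gamma/4}.
\]
The same argument applies to the matrices $-Z_i$, because $X_S^{2\ell}$ and $H$
do not change. By \eqref{eq-zeta} we may sum over $\pi\in\CR$, and
Corollary~\ref{cor-trick} gives \eqref{eq-few}.

\emph{Step} III: \emph{conclusion.} Apply Proposition~\ref{prop-iter} to $\CR$
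with $k=1$, threshold $2\theta$, $\tau_0=M^{-\gamma/4}$ and
$\tau_1=\tau_0^{6\sqrt s}\le M^{-2}$. We have $p_0\to0$ by \eqref{eq-few}. By
Lemma~\ref{lem-bennett} and \eqref{eq-zeta}, $\sum q_\alpha\to0$. Since
$2\theta+8/\sqrt s\le\ep$, with high probability at most $2M^{-2}N<N/M$
eigenvalues of $X$ lie outside $[-\ep,\ep]$, for every $\pi\in\CR$. This proves
$(H_{j+1})$.
\end{proof}

\begin{remark}
Lemma~\ref{lem-word} requires $m^3t$ to be small compared with $n$. This is the
reason why a bounded number of steps does not reach all the representations of
$S_n$.
\end{remark}

\section{Random Cayley graphs of finite simple groups}\label{sec-simple}

We now prove Theorem B. An average over $d$ indices is the mean of the averages
over all subsets of a given smaller size. So $\E\,\lambda(G;g_1,\dots,g_d)$ is
nonincreasing in $d$, and for fixed $G$ it tends to $0$. It is therefore enough
to treat one suitable value of $d$ for each sufficiently large $G$. By the
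classification of finite simple groups, $G$ is then alternating or of Lie type.
We fix $0<\theta<1$ and $s=\lceil(51/\theta)^2\rceil$, and show that
$\lambda\le4\theta$ with probability tending to $1$ as $|G|\to\infty$.

\begin{proof}[Proof of Theorem {\rm B} for $A_n$]
Let $\delta>0$, $d=\lceil\delta\log n\rceil$, $k=\lfloor d/(4s)\rfloor$ and
$\eta=\min\{\frac14,\frac\delta{8s}\}$. Let $d_0$ be given by
Theorem~\ref{thm-perm} for $\eta$ and $\ep=\theta$.

A uniform element of $A_n^{d_0}$ is a uniform element of $S_n^{d_0}$ conditioned
on an event of probability $2^{-d_0}$. Every nontrivial irreducible
representation of $A_n$ occurs in the restriction of an irreducible
representation of $S_n$ of dimension $>1$ and at most twice as large. So a block
of $d_0$ uniform elements of $A_n$ is \emph{good} with high probability, in the
following sense: in every nontrivial irreducible representation of $A_n$, the
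average over the block has at most $2\exp(-n^{1-\eta})N$ eigenvalues outside
$[-\theta,\theta]$. Let $\beta_n\to0$ be the probability that a block is not
good.

Let $|I|=d-2sk\ge d/2$, and cut $I$ into blocks of size $d_0$ and a remainder of
size less than $d_0$. Except with probability at most
$2^d\beta_n^{\theta d/(2d_0)}=o(2^{-k})$, the blocks which are not good contain
at most $\theta|I|$ indices. In that case, consider the intersection of the
spectral subspaces for $[-\theta,\theta]$ of all good blocks. On it the
quadratic form of $\pm X_I$ is at most $2\theta+d_0/|I|\le3\theta$. Hence
\[
\nu(\pm X_I,3\theta)\le\tau_0N,\qquad\text{where }\tau_0=2d\exp(-n^{1-\eta}),
\]
in all nontrivial irreducible representations.

Apply Proposition~\ref{prop-iter} and Lemma~\ref{lem-bennett} to all these
representations, with threshold $3\theta$ and
$\tau_{j+1}=\tau_j^{6\sqrt s}$. Here $|\CA|\le4\e^{3\sqrt n}$, so the exceptional
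probability is at most $2^k(p_0+8\e\tau_0|\CA|)=o(1)$. Since
$(6\sqrt s)^k\ge\e^k\ge n^{2\eta}/\e$, we have $\tau_k<1/n!$ for large $n$. Thus
$\lambda\le3\theta+8/\sqrt s\le4\theta$ with high probability.
\end{proof}

\begin{proof}[Proof of Theorem {\rm B} for groups of Lie type]
Let $D$ be the least dimension of a nontrivial irreducible representation of
$G$. If $G$ has rank $r$ over $\F_q$, then $|G|\le q^{Cr^2}$ and $D\ge q^{r/C}$
\cite{LaSe}, and $G$ has at most $q^{Cr}$ conjugacy classes \cite{FG}. All we use
is that
\begin{equation}\label{eq-lie}
\log|G|\le C(\log D)^2,\quad\text{and $G$ has at most $D^C$ irreducible
representations.}
\end{equation}

Fix a nontrivial irreducible $\pi$ of dimension $N$. For projections $P,P'$ of
rank at most $\tau N$, consider
\[
f(g)=\tr\big(P'\pi(g)P\pi(g)^*\big)=N^{-1}\|P'\pi(g)P\|_\HS^2 .
\]
Its mean is $\tr P\,\tr P'\le\tau^2$. The function $f-\E f$ is a matrix
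coefficient of the conjugation action on the matrices of trace zero, with two
vectors of length at most $\sqrt\tau$ for the inner product given by $\tr$. This
action has no invariant vectors, so Schur's relations show that $f$ has variance
at most $\tau^2/D$. By the inequalities of Markov and Chebyshev,
\[
\PP\big(f(g)>2\tau^{3/2}\big)\le\min\{\tau^{1/2},(D\tau)^{-1}\}\le D^{-1/3}.
\]
So for $|T|=s$ we have $\|P'X_TP\|_\HS^2\le2\tau^{3/2}N$, except with probability
$2sD^{-1/3}$. If this inequality holds and $\tau\le\tau_0:=(\theta^2/16)^4$, then
\[
2\sigma(P'X_TP,\theta/2)\le16\theta^{-2}\tau^{3/2}N\le\tau^{5/4}N .
\]

Put $\tau_{j+1}=\tau_j^{5/4}$, $k=\lceil5\log\log|G|\rceil$ and $d_1=4sk$. Then
$\tau_k<1/|G|$. For $i\ne j$ we have $\E|\tr Z_iZ_j|\le1/N$, since an irreducible
character has mean square $1$. So for $|I|=2sk$, except with probability
$D^{-1/2}$,
\[
\tr X_I^2\le|I|^{-1}+D^{-1/2}\le\theta^2\tau_0
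\]
when $G$ is large, and then $\nu(\pm X_I,\theta)\le\tau_0N$. Now apply
Proposition~\ref{prop-iter} to the single representation $\pi$. It shows that the
average over $d_1$ random elements has norm at most $2\theta$, except with
probability
\[
2^k\big(D^{-1/2}+8sD^{-1/3}\big)\le D^{-1/4}.
\]
The last inequality holds for large $G$ by \eqref{eq-lie}.

Finally take $d=bd_1$ elements, divided into $b$ independent blocks. For a given
$\pi$, the probability that more than $\theta b$ of the block averages have norm
$>2\theta$ is at most $2^bD^{-\theta b/4}$. By \eqref{eq-lie} we can choose $b$,
depending only on $\theta$, so that the sum of these probabilities over all $\pi$
tends to $0$. Then $\lambda\le3\theta$ with probability tending to $1$, and
$d=O(\log\log|G|)$ with a constant depending only on $\theta$.
\end{proof}

\section{Other applications}\label{sec-other}

\begin{proof}[Proof of Corollary {\rm1}]
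For $t\le n^{1-\eta}$ and large $n$, every irreducible constituent of the space
of functions of mean zero on $t$-tuples of distinct points has dimension between
$2$ and $n^t\le\exp(n^{1-\eta/2})$. Apply Theorem~C with $\eta/2$ and
$\ep=\frac12$.
\end{proof}

For the diameter we follow the scheme of Babai and Hayes \cite{BH} and of
\cite{HSZ}: produce one cycle as a power of a short word, and then conjugate it.
These papers use $3$-cycles. Theorem~\ref{thm-perm} allows cycles of length
almost $n$. We also need a theorem of Liebeck and Shalev \cite[Thm.~1.1]{LS1}: if
$K\ne\{1\}$ is a conjugacy class in a nonabelian finite simple group $G$, then
$K^j=G$ for all $j\ge C\log|G|/\log|K|$.

\begin{proof}[Proof of Corollary {\rm2}]
It suffices to prove the bound $Cn^{1+2\eta}\log n$ for $0<\eta\le\frac18$. Let
$g_1,\dots,g_{d_0}$ satisfy the conclusion of Theorem~\ref{thm-perm} with
$\ep=\frac12$, let $X$ be formed from them, and let $g$ be one further uniform
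permutation.

For large $n$ there is a prime $r\in[n^{1-2\eta},2n^{1-2\eta}]$ which does not
divide $n(n-1)$, since at most two primes in this interval do. Let $f$ be the
indicator function of the permutations of cycle type $(n-r,r)$ or
$(n-r-1,r,1)$. These two classes have opposite signs, and each has density at
least $n^{-2}$. So $f=f_0+f_1$, where $f_0\ge n^{-2}$ is constant on the cosets
of $A_n$, and $f_1=\sum_{\chi(1)>1}a_\chi\chi$ with $\sum|a_\chi|^2\le1$.

Let $w$ be a product of $\ell=\lceil3\log_2n\rceil$ independent uniform letters
$g_i^{\pm1}$. By Schur's relations, with $\tr_\chi$ the normalized trace in the
representation with character $\chi$,
\[
\E_g\big|\E_wf_1(gw)\big|^2=\sum_\chi|a_\chi|^2\,\tr_\chi(X^{2\ell})
\le4^{-\ell}+\exp(-n^{1-\eta})\le n^{-5}.
\]
Hence $\E_wf(gw)>0$ with probability at least $1-1/n$. In that case some word of
length $\ell+1$ has one of the two cycle types. Raising it to the power $n-r$ or
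$n-r-1$, respectively, we obtain an $r$-cycle of word length at most
$n(\ell+1)$.

We have $n^r\le\exp(n^{1-\eta})$ for large $n$. So $\|X\|\le\frac12$ on the
functions of mean zero on $r$-tuples of distinct points, and any such tuple is
carried to any other by a word of length at most $r\log_2n+1$. By conjugation,
every $r$-cycle has word length at most $Cn\log n$. The $r$-cycles form a
conjugacy class of $A_n$ with at least $(r-1)!$ elements. By the theorem of
Liebeck and Shalev, each element of $A_n$ is therefore a product of at most
$Cn/r\le Cn^{2\eta}$ of them. If the generated group is $S_n$, one more letter
reaches the odd permutations.
\end{proof}

\begin{proof}[Proof of Corollary {\rm3}]
For a $2$-transitive action, the representation on the functions of mean zero on
$\Omega$ is irreducible. Apply Theorem~A with $N=|\Omega|-1$.
\end{proof}

\end{document}
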